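# The pseudo-intersection and tower numbers can differ at uncountable cardinals

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\kappa=\kappa^{<\kappa}$ be uncountable. We show that $\mathfrak p(\kappa)<\mathfrak t(\kappa)$ holds in a cardinal-preserving forcing extension, answering a question of Fischer, Montoya, Schilhan and Soukup. Starting from GCH we obtain $\mathfrak p(\kappa)=\kappa^{+\omega}$ and $\mathfrak t(\kappa)=\kappa^{+\omega+1}$. These are the least possible values: we prove in ZFC that $\mathfrak p(\kappa)=\mathfrak t(\kappa)$ whenever $\mathfrak p(\kappa)<\kappa^{+\omega}$. Under SCH, equality holds whenever $\mathfrak p(\kappa)$ is a successor cardinal.

## 1. Introduction

Throughout, $\kappa$ is uncountable and $\kappa^{<\kappa}=\kappa$. "Almost all" means all but fewer than $\kappa$, and $A\subseteq^*B$ means $|A\setminus B|<\kappa$.

A family of subsets of a set of size $\kappa$ has the *strong intersection property* (SIP) if any fewer than $\kappa$ of its members have intersection of size $\kappa$. A *pseudo-intersection* of the family is a set of size $\kappa$ almost contained in every member. The cardinal $\mathfrak p(\kappa)$ is the least size of a family with the SIP and no pseudo-intersection. The cardinal $\mathfrak t(\kappa)$ is the least size of such a family that is well-ordered by $\supseteq^*$.

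We use the standard facts that $\mathfrak t(\kappa)$ is regular and that
$$\kappa^+\le\mathfrak p(\kappa)\le\mathfrak t(\kappa)\le\mathfrak b(\kappa)\le2^\kappa,$$
where $\mathfrak b(\kappa)$ is the bounding number ([SS, Lemma 1], [BFFM, Lemma 31]). The following is immediate from the definition.

**(T)** If $\nu$ is regular and $\kappa\le\nu<\mathfrak t(\kappa)$, then every $\subseteq^*$-decreasing $\nu$-sequence of sets of size $\kappa$ has a pseudo-intersection.

### Previous results

Malliaris and Shelah [MS] proved $\mathfrak p=\mathfrak t$ at $\omega$. For uncountable $\kappa$, a theorem of Shelah and Spasojević [SS, Theorem 7] gives $\mathfrak t(\kappa)\le\operatorname{cf}(2^\kappa)$. Garti [G] proved that $\mathfrak p(\kappa)=\mathfrak t(\kappa)$ if $\mathfrak p(\kappa)=\kappa^+$ or $\operatorname{cf}(2^\kappa)\le\kappa^{++}$, and that $\operatorname{cf}(\mathfrak p(\kappa))\ne\kappa$.

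The main theorem of Fischer, Montoya, Schilhan and Soukup [FMSS] states that either $\mathfrak p(\kappa)=\mathfrak t(\kappa)$ or there is a club-supported $(\mathfrak p(\kappa),\lambda)$-gap of slaloms for some $\lambda<\mathfrak p(\kappa)$. They deduce that $\mathfrak p(\kappa)$ is regular. They ask whether $\mathfrak p(\kappa)=\mathfrak t(\kappa)$ always holds, and whether it holds at least for measurable or compact $\kappa$. To my knowledge both questions have remained open.

### New results

**Theorem A.** Let $\mu>\kappa$ be a strong limit cardinal with $\operatorname{cf}\mu<\kappa$. There is a ${<}\kappa$-directed closed, $\kappa^+$-cc poset of size $2^\mu$ that forces
$$\mathfrak p(\kappa)=\mu<\mathfrak t(\kappa).$$

Under GCH, take $\mu=\kappa^{+\omega}$. Counting names, the extension satisfies $\mathfrak p(\kappa)=\kappa^{+\omega}$ and $\mathfrak t(\kappa)=2^\kappa=\kappa^{+\omega+1}$. In particular, $\mathrm{CH}+\mathfrak p(\aleph_1)<\mathfrak t(\aleph_1)$ is consistent relative to ZFC.

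By Laver [L], supercompactness can be made indestructible under ${<}\kappa$-directed closed forcing. So, relative to a supercompact cardinal, the inequality can hold at a supercompact $\kappa$. Both questions therefore have negative answers.

**Theorem B.** If $\mathfrak p(\kappa)$ is a successor cardinal, then $\mathfrak t(\kappa)\le\mathfrak p(\kappa)^{<\kappa}$. Consequently $\mathfrak p(\kappa)=\mathfrak t(\kappa)$ in each of these cases:

1. $\mathfrak p(\kappa)<\kappa^{+\omega}$, which holds for instance if $\operatorname{cf}(2^\kappa)<\kappa^{+\omega}$;
2. the Singular Cardinals Hypothesis (SCH) holds and $\mathfrak p(\kappa)$ is a successor cardinal.

The two cases follow from the first assertion, because $\mathfrak p(\kappa)^{<\kappa}=\mathfrak p(\kappa)$ by Hausdorff's formula and by SCH respectively. In these cases Theorem B removes the gap alternative from the dichotomy of [FMSS].

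### A correction to [FMSS]

Theorem A contradicts the assertion that $\mathfrak p(\kappa)$ is always regular. It also shows that the dichotomy of [FMSS] needs an additional hypothesis.

Recall that a club-supported slalom is a map from a set in the club filter to $[\kappa]^{<\kappa}\setminus\{\emptyset\}$. Two slaloms are compared by inclusion at almost all points of their common domain. A $(\mu,\lambda)$-gap is an increasing $\mu$-sequence lying below a decreasing $\lambda$-sequence, with no slalom in between.

If $\operatorname{cf}\mu<\kappa$, there is no such gap. Indeed, take a cofinal subsequence of the lower side of length $\operatorname{cf}\mu$. Its pointwise union, on the intersection of the domains, lies between the two sides. So both alternatives of the dichotomy fail in the model of Theorem A.

The proof in the arXiv version of [FMSS] treats a certain decreasing sequence of length $\mathfrak p(\kappa)$ as a tower. Its verification of the SIP bounds fewer than $\kappa$ indices below $\mathfrak p(\kappa)$, which for the full sequence requires $\operatorname{cf}(\mathfrak p(\kappa))\ge\kappa$. No result of [FMSS] is used below.

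## 2. Proof of Theorem A

Put $\sigma=\operatorname{cf}\mu$ and $\Lambda=2^\mu$. Fix an increasing sequence of cardinals $\langle\mu_n:n<\sigma\rangle$ cofinal in $\mu$.

The forcing adds $\mu$ sets with the SIP, and it adds a pseudo-intersection to every smaller family with the SIP. Additional "guard" coordinates prevent the $\mu$ sets from acquiring a pseudo-intersection. A guard requires extensions of a condition to contain copies of it inside prescribed elementary submodels. Reflecting conditions into submodels is familiar from Todorčević's side condition method.

### 2.1. Conditions and bookkeeping

Let $P$ be the set of all $p=(\delta^p,u^p,\langle s^p_i,a^p_i:i\in u^p\rangle)$ such that
$$\delta^p<\kappa,\qquad u^p\in[\Lambda]^{<\kappa},\qquad s^p_i\subseteq\delta^p,\qquad a^p_i\in[\mu]^{<\kappa}.$$
We call $\delta^p$ the *height*, $u^p$ the *support*, and the sets $s^p_i$ the *stems* of $p$. Let $P_j=\{p:u^p\subseteq j\}$. Let $p{\restriction}j\in P_j$ be the restriction of $p$ to the coordinates below $j$, with the same height.

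Write $q\sqsupseteq p$ if $\delta^q\ge\delta^p$, $u^q\supseteq u^p$, and for all $i\in u^p$ we have $s^q_i\cap\delta^p=s^p_i$ and $a^q_i\supseteq a^p_i$.

The set $P$ has size $\Lambda$ and is fixed before its order is defined. This lets us do all the bookkeeping now.

* A *diagonalization task* is a pair $(\lambda,R)$, where $\lambda<\mu$, $R\subseteq\lambda\times\kappa\times P$ and $|R|\le\mu$.
* A *guard task* is a set $R\subseteq\mu\times P$ with $|R|\le\mu$.

There are $\Lambda^\mu=\Lambda$ tasks, and $\operatorname{cf}\Lambda>\mu$. So we can assign to each task its own coordinate $i\in[\mu,\Lambda)$, such that all conditions occurring in the task belong to $P_i$. We speak of a *diagonalizing coordinate* $i$ with task $(\lambda_i,R_i)$, and of a *guard* $k$ with task $R_k$.

### 2.2. Copies and the order

We define the order on $P_j$ by recursion on $j\le\Lambda$. Smaller conditions are stronger, and $q\le p$ will always imply $q\sqsupseteq p$.

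Suppose that $k$ is a guard and the order $\le_k$ on $P_k$ has been defined. Let
$$\mathfrak A_k=(H(\Lambda^+),\in,\mu,P_k,\le_k,R_k).$$
Choose an increasing sequence $\langle N^k_n:n<\sigma\rangle$ of elementary submodels of $\mathfrak A_k$ such that:

* **(N1)** $H(\kappa)\cup\mu_n\subseteq N^k_n$ and $|N^k_n|<\mu$.
* **(N2)** If $S\subseteq N^k_{n+1}$ and $|S|\le|N^k_n|$, then every type over $S$ realized in $\mathfrak A_k$ is realized in $N^k_{n+1}$.

For (N2), take the union of a suitable elementary chain of length $|N^k_n|^+$ of models of size $2^{|N^k_n|+\mu_{n+1}}<\mu$. At a limit $n<\sigma$, the union of the earlier models has size less than $\mu$, so the construction continues.

A *$(k,n)$-copy* of $p\in P_k$ is an element $p'\in N^k_{n+1}$ with the same type as $p$ over $N^k_n$ in $\mathfrak A_k$. Then $p'\in P_k$, the two heights are equal, and the two supports have the same order type. Let $\pi=\pi_{p,p'}:u^p\to u^{p'}$ be the order isomorphism. Copies have the following properties.

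* **(C1)** $u^{p'}\subseteq N^k_{n+1}$, and $(p,i)$ and $(p',\pi(i))$ have the same type over $N^k_n$. In particular $s^{p'}_{\pi(i)}=s^p_i$, and $\pi(i)<\mu$ if and only if $i<\mu$.
* **(C2)** If $p$ and $p'$ have the same type over a set $S\supseteq N^k_n$, and $\pi(i)\in S$, then $\pi(i)=i$ and $a^{p'}_i\cap S=a^p_i\cap S$.
* **(C3)** If $q\le_kp$ and $q'$ is a $(k,n)$-copy of $q$, then there is a $(k,n)$-copy $p'$ of $p$ with $q'\le_kp'$ and $\pi_{p,p'}\subseteq\pi_{q,q'}$.

Properties (C1) and (C2) hold because each $i\in u^p$ is definable from $p$ and its position in $u^p$, which is an ordinal below $\kappa$.

For (C3), note that $p$ is definable from $q$ and a parameter in $H(\kappa)$. This parameter lists $\delta^p$, the positions of the members of $u^p$ in $u^q$, and the positions of the members of each $a^p_i$ in $a^q_i$. Applying the same definition to $q'$ gives $p'\in N^k_{n+1}$ such that $(q',p')$ and $(q,p)$ have the same type over $N^k_n$.

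**Definition.** We put $q\le p$ if $q\sqsupseteq p$ and the following two clauses hold.

* **(D)** If $i\in u^p$ is diagonalizing, $e\in s^q_i\setminus\delta^p$ and $\zeta\in a^p_i\cap\lambda_i$, then there is $w$ with $(\zeta,e,w)\in R_i$ and $q{\restriction}i\le w$.
* **(G)** If $k\in u^p$ is a guard and $\delta^p\le t<\delta^q$, then for all sufficiently large $n<\sigma$ there is a $(k,n)$-copy $p'$ of $p{\restriction}k$ such that $q{\restriction}k\le p'$ and
$$t\notin s^q_{\pi(\alpha)}\quad\text{for all }\alpha\in(u^p\cap\mu)\setminus N^k_{n+1},$$
where $\pi=\pi_{p\restriction k,\,p'}$.

The clause at a coordinate $i$ refers only to the order on $P_i$. So the recursion is legitimate, and the orders on the various $P_j$ agree. We use the following immediate consequences without comment.

* If $q\le p$, then $q{\restriction}j\le p{\restriction}j$.
* For $p\in P_j$, we have $q\le p$ if and only if $q{\restriction}j\le p$.
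* If $q\sqsupseteq p$ and $\delta^q=\delta^p$, then $q\le p$. So we may freely enlarge the support and the sets $a_i^p$.

### 2.3. Basic properties

**Lemma 2.1.** The relation $\le$ is a partial order on $P$. It is ${<}\kappa$-directed closed and $\kappa^+$-cc.

*Proof.* Reflexivity and antisymmetry are clear. We prove transitivity on $P_j$ by induction on $j$. Let $r\le q\le p$. Clearly $r\sqsupseteq p$.

Consider (D) for $r$ and $p$ at $i,e,\zeta$. If $e<\delta^q$, then $e\in s^q_i$, and a witness for $q\le p$ works by transitivity on $P_i$. If $e\ge\delta^q$, use $r\le q$ and $\zeta\in a^q_i$.

Consider (G) at $k,t$. If $t<\delta^q$, the witnesses for $q\le p$ work, by transitivity on $P_k$ and because $r\sqsupseteq q$. If $t\ge\delta^q$, then for all large $n$ the relation $r\le q$ supplies a witnessing $(k,n)$-copy $q'$ of $q{\restriction}k$. By (C3) there is a copy $p'$ of $p{\restriction}k$ with $r{\restriction}k\le q'\le p'$, whose isomorphism is a restriction of that of $q'$. This $p'$ is a witness for $r$ and $p$.

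Next let $D\subseteq P$ be directed, with $0<|D|<\kappa$. Define $q$ by taking the supremum of the heights and the unions of the supports, of the stems, and of the sets $a_i$. By directedness, $q\sqsupseteq p$ for all $p\in D$. We show by induction on $j$ that $q{\restriction}j\le p{\restriction}j$ for all $p\in D$.

Consider an instance of (D) or (G) at a coordinate $i<j$. Choose $r\in D$ below $p$ whose height exceeds the relevant $e$ or $t$. By induction $q{\restriction}i\le r{\restriction}i$. So the witnesses for $r\le p$ also work for $q$.

Finally, by $\kappa^{<\kappa}=\kappa$ and the $\Delta$-system lemma, among any $\kappa^+$ conditions there are two with the same height and the same stems on their common support. Their coordinatewise union extends both. ∎

Thus $P$ preserves cofinalities and adds no sequences of ordinals of length less than $\kappa$. In particular it preserves $\kappa^{<\kappa}=\kappa$.

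**Lemma 2.2.** For every $p$ there is $q\le p$ such that $\delta^q=\delta^p+1$ and $\delta^p\in s^q_\alpha$ for all $\alpha\in u^p\cap\mu$.

*Proof.* Put $\delta=\delta^p$. Call a family of conditions of height $\delta$ *coherent* if any two members have the same stems on their common support. We build a coherent family $W\ni p$ of size less than $\kappa$ with the following property.

$(*)$ For every $w\in W$, every guard $k\in u^w$ and every $n<\sigma$, the family $W$ contains a $(k,n)$-copy of $w{\restriction}k$ whose isomorphism satisfies $\pi(\alpha)\notin u^p$ for all $\alpha\in(u^w\cap\mu)\setminus N^k_{n+1}$.

To meet one requirement $(w,k,n)$, let $U$ be the union of the supports of the conditions chosen so far, and put $S=N^k_n\cup(U\cap N^k_{n+1})$. By (N2), choose $w'\in N^k_{n+1}$ with the same type as $w{\restriction}k$ over $S$.

If $\pi(i)\in U$, then $\pi(i)\in S$ by (C1), so $\pi(i)=i$ by (C2), and $s^{w'}_i=s^w_i$. Hence adding $w'$ preserves coherence. If $\alpha\notin N^k_{n+1}$, then $\pi(\alpha)\ne\alpha$, so $\pi(\alpha)\notin U$, and in particular $\pi(\alpha)\notin u^p$.

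Start with $\{p\}$ and proceed in $\omega$ rounds. In each round, meet one after another the fewer than $\kappa$ requirements arising from earlier rounds. Since $\kappa$ is regular and uncountable, the resulting family $W$ has size less than $\kappa$.

Obtain $q$ from the coordinatewise union of $W$ by raising the height to $\delta+1$ and adding $\delta$ to exactly the stems indexed by $u^p\cap\mu$. By induction on $j$, we have $q{\restriction}j\le w{\restriction}j$ for all $w\in W$. Indeed, (D) is vacuous, and (G) follows from $(*)$ and the induction hypothesis at $k$. In particular $q\le p$. ∎

By Lemmas 2.1 and 2.2, every condition has extensions of arbitrarily large height below $\kappa$.

The next lemma shows that the guards do not obstruct the diagonalization of small families. It is the only place where $\lambda_i<\mu$ is used.

**Lemma 2.3.** Let $i\in u^p$ be diagonalizing, let $q\le p$, and let $\delta^p\le e<\delta^q$. Suppose that for each $\zeta\in a^p_i\cap\lambda_i$ there is $w_\zeta\ge q$ with $(\zeta,e,w_\zeta)\in R_i$. Then there is $r\le p$ with $e\in s^r_i$.

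*Proof.* Put $\delta=\delta^p$. Let $r$ agree with $q$, except that
$$s^r_i=(s^q_i\cap\delta)\cup\{e\},\qquad s^r_j=s^q_j\cap\delta\quad\text{for }j\in u^q\text{ with }j>i.$$
Thus $r{\restriction}i=q{\restriction}i$. We do not claim that $r\le q$.

Call a condition $w$ *admissible* if

* $\delta^w=\delta$ and $q\le w$, and
* either $i\notin u^w$ or $a^w_i\cap\lambda_i\subseteq a^p_i$.

The condition $p$ is admissible. So it suffices to prove, by induction on $j\le\Lambda$, that $r{\restriction}j\le w{\restriction}j$ for every admissible $w$.

Let $w$ be admissible. Clearly $r\sqsupseteq w$. The clauses at coordinates below $i$ hold because $r{\restriction}i=q{\restriction}i$. At $i$, the only new point is $e$, and the conditions $w_\zeta\in P_i$ witness (D). At diagonalizing coordinates above $i$ there are no new points.

It remains to check (G) at a guard $k\in u^w$ with $i<k<j$, for a given $t\in[\delta,\delta^q)$. For all sufficiently large $n$ we have:

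1. $\lambda_i\subseteq N^k_n$;
2. if $i\in\bigcup_{m<\sigma}N^k_m$, then $i\in N^k_n$;
3. some $(k,n)$-copy $w'$ of $w{\restriction}k$ witnesses (G) for $q\le w$ at $k,t$.

Such a $w'$ is admissible. It has height $\delta$, and $q\le w'$. If $i\in u^{w'}$, then $i\in N^k_{n+1}$ by (C1), so $i\in N^k_n$ by 2. Then (C2) and 1 give $i\in u^w$ and
$$a^{w'}_i\cap\lambda_i=a^w_i\cap\lambda_i\subseteq a^p_i.$$

By the induction hypothesis at $k$, we have $r{\restriction}k\le w'$. The conditions $r$ and $q$ have the same stems at coordinates below $\mu$. So $w'$ witnesses (G) for $r$ and $w$. ∎

### 2.4. The extension

Let $G\subseteq P$ be generic, and put $E_i=\bigcup\{s^p_i:p\in G,\ i\in u^p\}$. If $p\in G$ and $i\in u^p$, then $E_i\cap\delta^p=s^p_i$.

**Lemma 2.4.** In $V[G]$, $\mathfrak p(\kappa)\ge\mu$.

*Proof.* Let $\lambda<\mu$, and suppose that $p_0\in G$ forces that $\langle\dot A_\zeta:\zeta<\lambda\rangle$ is a family of subsets of $\kappa$ with the SIP. Using nice names and the $\kappa^+$-cc, we may assume that
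$$\dot A_\zeta=\{(\check e,w):(\zeta,e,w)\in R\}$$
for a diagonalization task $(\lambda,R)$. Let $i$ be its coordinate.

Let $p\le p_0$ with $i\in u^p$. Since the SIP is forced, some $q\le p$ forces a particular $e\ge\delta^p$ into $\dot A_\zeta$ for all $\zeta\in a^p_i\cap\lambda$. By closure, we may extend $q$ so that the hypotheses of Lemma 2.3 hold. Hence some $r\le p$ has $e\in s^r_i$. Heights can be made arbitrarily large, so by density $E_i$ is unbounded.

Given $\zeta<\lambda$, choose $p\in G$ with $i\in u^p$ and $\zeta\in a^p_i$. Clause (D) gives $E_i\setminus\delta^p\subseteq A_\zeta$. So $E_i$ is a pseudo-intersection. ∎

**Lemma 2.5.** In $V[G]$, the family $\{E_\alpha:\alpha<\mu\}$ has the SIP and no pseudo-intersection.

*Proof.* Every subset of $\mu$ of size less than $\kappa$ lies in $V$. So the SIP follows from Lemma 2.2 by density.

Suppose that $p_0$ forces $\dot X\subseteq\kappa$ to be a pseudo-intersection. For each $\alpha<\mu$, choose a maximal antichain $\mathcal B_\alpha$ below $p_0$ consisting of conditions $w$ such that
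$$w\Vdash\dot X\setminus\delta^w\subseteq\dot E_\alpha.$$
Then $R=\{(\alpha,w):\alpha<\mu,\ w\in\mathcal B_\alpha\}$ is a guard task. Let $k$ be its coordinate.

For each $n<\sigma$ choose $\alpha_n\in\mu\setminus N^k_{n+1}$. Since $\sigma<\kappa$, there is $p\le p_0$ such that $k\in u^p$ and, for every $n<\sigma$, we have $\alpha_n\in u^p$ and $p$ extends a member of $\mathcal B_{\alpha_n}$. Thus for every $n$,
$$\mathfrak A_k\models\exists w\,\big((\alpha_n,w)\in R_k\ \wedge\ p{\restriction}k\le_kw\big).\tag{1}$$

Choose $q\le p$ and $t\in[\delta^p,\delta^q)$ with $q\Vdash t\in\dot X$. By (G), there are $n$ and a $(k,n)$-copy $p'$ of $p{\restriction}k$ such that $q\le p'$ and $t\notin s^q_\beta$, where $\beta=\pi(\alpha_n)$. So $q\Vdash t\notin\dot E_\beta$.

By (1) and (C1), $p'$ extends some $w'\in\mathcal B_\beta$. Now $q\le w'$ and $\delta^{w'}\le\delta^{p'}=\delta^p\le t$. Hence $q\Vdash t\in\dot E_\beta$, a contradiction. ∎

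So $\mathfrak p(\kappa)=\mu$ in $V[G]$. Since $\mathfrak t(\kappa)\ge\mu$ is regular and $\mu$ is singular, $\mathfrak t(\kappa)>\mu$. This proves Theorem A. ∎

## 3. Pseudo-intersections made of ultrafilters

We turn to Theorem B. The first step is a form of $\mathfrak p=\mathfrak t$ that does hold at $\kappa$, in which points are replaced by ultrafilters on small sets.

**Proposition 3.1.** Let $\mathcal A$ be a family of fewer than $\mathfrak t(\kappa)$ subsets of $H(\kappa)$ with the finite intersection property. Then there are ultrafilters $U_\xi$ $(\xi<\kappa)$ on $H(\kappa)$, each containing a set of size less than $\kappa$, such that every $A\in\mathcal A$ belongs to $U_\xi$ for almost all $\xi$.

We use a generic ultrapower, as in [MS]. To pass limit stages of small cofinality we adjoin limit points, an idea from [SS, §3]. Fix a cardinal $\theta$ with $\kappa+|\mathcal A|\le\theta<\mathfrak t(\kappa)$.

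**Lemma 3.2.** Let $\nu\in[\kappa,\theta]$ be regular, and let $Q_\beta(\xi)$, for $\beta<\nu$ and $\xi<\kappa$, be subsets of a fixed set of size $\kappa$. Suppose that whenever $\alpha\le\beta<\nu$, we have $\emptyset\ne Q_\beta(\xi)\subseteq Q_\alpha(\xi)$ for almost all $\xi$. Then there are $J\in[\kappa]^\kappa$ and a function $c$ on $J$ such that, for every $\beta$, $c(\xi)\in Q_\beta(\xi)$ for almost all $\xi\in J$.

*Proof.* We may assume that the fixed set is $\kappa$. Since $\nu<\mathfrak b(\kappa)$, there is $h:\kappa\to\kappa$ such that, for every $\beta$, $Q_\beta(\xi)\cap h(\xi)\neq\emptyset$ for almost all $\xi$. Apply (T) to the sets $\{(\xi,e):e\in Q_\beta(\xi)\cap h(\xi)\}$. A pseudo-intersection of them meets $\kappa$ columns. Choose one of its points in each of these columns. ∎

### 3.1. A generic ultrapower

Call an ultrafilter on $\kappa$ *bounded* if it contains a bounded set. A *cluster point* of a sequence in $\beta\kappa$ is a point in the closure of every final segment of the sequence. By compactness and $\kappa^{<\kappa}=\kappa$, there is a set $K$ of $\kappa$ bounded ultrafilters that contains the principal ultrafilters and contains a cluster point of every sequence from $K$ of limit length less than $\kappa$.

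Let $\mathbb Q$ be the set of sequences $X=\langle X_\xi:\xi<\kappa\rangle$ from $K$ with $\kappa\setminus\xi\in X_\xi$ for all $\xi$. Let $\overline X$ be the closure of the range of $X$ in $\beta\kappa$. Define
$$Y\le X\iff Y_\xi\in\overline X\text{ for almost all }\xi,$$
$$L(X)=\{A\subseteq\kappa:A\in X_\xi\text{ for almost all }\xi\}.$$

Given $X$ and $\xi_0<\kappa$, some ordinal $\eta<\kappa$ belongs to $X_\xi$ for all $\xi<\xi_0$. Every member of $\overline X$ containing $\kappa\setminus\eta$ then lies in the closure of $\{X_\xi:\xi\ge\xi_0\}$. This observation gives two facts about any $Y\le X$:

* **(Q1)** For some $\eta<\kappa$, every member of $\overline Y$ containing $\kappa\setminus\eta$ belongs to $\overline X$.
* **(Q2)** $L(X)\subseteq L(Y)$.

By (Q1), $\le$ is transitive. Every subsequence of $X$ of length $\kappa$ is a condition below $X$. Hence for each $A\subseteq\kappa$, the conditions $X$ with $A\in L(X)$ or $\kappa\setminus A\in L(X)$ form a dense open set.

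**Lemma 3.3.** Every decreasing sequence in $\mathbb Q$ of length less than $\theta^+$ has a lower bound.

*Proof.* It suffices to consider $\langle X^\beta:\beta<\nu\rangle$ with $\nu\le\theta$ infinite and regular.

If $\nu<\kappa$, let $Y_\xi\in K$ be a cluster point of $\langle X^\beta_\xi:\beta<\nu\rangle$. Then $\kappa\setminus\xi\in Y_\xi$. For almost all $\xi$, we have $X^\beta_\xi\in\overline{X^\alpha}$ simultaneously for all $\alpha\le\beta<\nu$. So $Y$ is a lower bound.

If $\nu\ge\kappa$, then by (Q1), Lemma 3.2 applies to
$$Q_\beta(\xi)=\{U\in K\cap\overline{X^\beta}:\kappa\setminus\xi\in U\}.$$
The sequence $\langle c(\xi):\xi\in J\rangle$, reindexed by $\kappa$, is a lower bound. ∎

Let $G\subseteq\mathbb Q$ be generic. It adds no $\theta$-sequences of ground-model elements, and $\mathcal U=\bigcup_{X\in G}L(X)$ is an ultrafilter on $\kappa$. By Lemma 3.3 and density:

* **(Q3)** Any at most $\theta$ members of $\mathcal U$ lie in a single $L(X)$ with $X\in G$.

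In $V[G]$, form the ultrapower $M=(H(\kappa),\in)^\kappa/\mathcal U$. An *internal class* is a subset of $M$ of the form $[D]=\prod_{\eta<\kappa}D(\eta)/\mathcal U$, where each $D(\eta)\subseteq H(\kappa)$. All such sequences $D$ lie in $V$.

We identify each element of $M$ with the set of its $M$-members. By Łoś's theorem, every subset of $M$ definable with parameters is an internal class. The intersection of an element of $M$ with an internal class is an element of $M$.

**Lemma 3.4.** Every decreasing sequence of nonempty internal classes of length less than $\theta^+$ has nonempty intersection.

*Proof.* Consider $\langle[D_\beta]:\beta<\nu\rangle$ with $\nu\le\theta$ infinite and regular, and choose $[f_\beta]\in[D_\beta]$. The sequences of representatives lie in $V$. By (Q3), there is $X^0\in G$ such that
$$\{\eta:f_\beta(\eta)\in D_\beta(\eta)\subseteq D_\alpha(\eta)\}\in L(X^0)\qquad(\alpha\le\beta<\nu).$$

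Work in $V$ and let $X\le X^0$. By density, it suffices to find $Y\le X$ and $f:\kappa\to H(\kappa)$ such that $\{\eta:f(\eta)\in D_\alpha(\eta)\}\in L(Y)$ for all $\alpha<\nu$. Passing to a subsequence, we may assume that there are pairwise disjoint bounded sets $I_\xi\in X_\xi$.

Suppose $\nu<\kappa$. Let $f$ agree with $f_\beta$ on $I_{\nu\cdot\xi+\beta}$ for all $\xi<\kappa$ and $\beta<\nu$. Let $Y_\xi\in K$ be a cluster point of $\langle X_{\nu\cdot\xi+\beta}:\beta<\nu\rangle$. Then $Y\le X$. For each $\alpha$ and almost all $\xi$, the set $\{\eta:f(\eta)\in D_\alpha(\eta)\}$ belongs to $X_{\nu\cdot\xi+\beta}$ for all $\beta\in[\alpha,\nu)$. Hence it belongs to $Y_\xi$.

Suppose $\nu\ge\kappa$. Apply Lemma 3.2 to
$$Q_\beta(\xi)=\big\{g:I_\xi\to H(\kappa)\ \big|\ \{\eta\in I_\xi:g(\eta)\in D_\beta(\eta)\}\in X_\xi\big\}\subseteq H(\kappa).$$
Let $f$ extend $\bigcup_{\xi\in J}c(\xi)$, and let $Y$ be the subsequence of $X$ indexed by $J$. ∎

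### 3.2. Saturation

The next lemma is a version of the central theorem of [MS]; see also [U]. We give a direct proof. The use of a colouring of pairs from $\tau^+$ is due to Malliaris and Shelah.

**Lemma 3.5.** Every family of at most $\theta$ internal classes with the finite intersection property has nonempty intersection.

*Proof.* Suppose that $\nu\le\theta$ is the least size of a counterexample. Then $\nu$ is infinite, and any fewer than $\nu$ internal requirements that are finitely satisfiable can be satisfied together. We refer to this as *minimality*.

**Claim.** Let $\tau<\nu$ be an infinite cardinal. Let $\langle C_\alpha:\alpha<\tau\rangle$ be a $\subseteq$-decreasing sequence of elements of $M$, and let $d_\gamma\in\bigcap_\alpha C_\alpha$ for $\gamma<\nu$. Then some $C\in M$ contains every $d_\gamma$ and is included in every $C_\alpha$.

*Proof of the claim.* Choose $g(i,j)<\tau$ for $i<j<\tau^+$ so that $g(\cdot,j)$ is injective for each $j$.

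A *system* is a quadruple $(Z,Y,R,h)\in M$ that satisfies the following in $M$:

* $R$ is a function on $Y$ whose values are subsets of $Z$, any two of them comparable under inclusion;
* $h$ is a function on $[Y]^2$, and $R(x)\cap R(y)\subseteq h\{x,y\}$ for distinct $x,y\in Y$.

A system $(Z',Y',R',h')$ *extends* $(Z,Y,R,h)$ if $Z\subseteq Z'$, $Y\subseteq Y'$, $h\subseteq h'$, and $R(y)\subseteq R'(y)$ for all $y\in Y$.

We construct an increasing sequence of systems $(Z_\gamma,Y_\gamma,R_\gamma,h_\gamma)$ for $\gamma<\nu$, and distinct points $y_i$ for $i<\tau^+$. Note that $\tau^+\le\nu$. Writing $\gamma^*=\min(\gamma,\tau^+)$, we require:

* (a) $\{d_\beta:\beta<\gamma\}\subseteq Z_\gamma\subseteq C_\alpha$ for all $\alpha<\tau$;
* (b) $y_i\in Y_\gamma$ and $R_\gamma(y_i)=Z_\gamma$ for $i<\gamma^*$;
* (c) $h_\gamma\{y_i,y_j\}=C_{g(i,j)}$ for $i<j<\gamma^*$.

Start with the empty system. At a limit $\gamma$, we need a system that extends all earlier ones, with $Z\subseteq C_\alpha$ for $\alpha<\tau$ and $R(y_i)=Z$ for $i<\gamma^*$. Any finitely many of these requirements are met by a sufficiently late earlier system. So minimality gives such a system, and it satisfies (a)–(c).

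To pass from $\gamma$ to $\gamma+1$, use minimality to find $D\in M$ such that

* $D\subseteq\{x\in Y_\gamma:R_\gamma(x)=Z_\gamma\}$,
* $d_\gamma\in h_\gamma\{x,y\}$ for all distinct $x,y\in D$, and
* $y_i\in D$ for all $i<\gamma^*$.

Finite sets of the $y_i$ witness finite satisfiability. Put $Z_{\gamma+1}=Z_\gamma\cup\{d_\gamma\}$. Enlarge $R_\gamma(x)$ to $Z_{\gamma+1}$ for $x\in D$, and leave the other values unchanged. The result is a system, because $R(x)\cap R(y)$ changes only when both $x$ and $y$ lie in $D$.

If $\gamma<\tau^+$, we also add a new point $y_\gamma\notin Y_\gamma$ with $R_{\gamma+1}(y_\gamma)=Z_{\gamma+1}$. By minimality there is a function $F\in M$ on $Y_\gamma$ such that $F(x)\supseteq Z_{\gamma+1}$ for all $x$, and $F(y_i)=C_{g(i,\gamma)}$ for all $i<\gamma$. Put $h_{\gamma+1}\{x,y_\gamma\}=F(x)$. This completes the construction.

By Lemma 3.4, some system $(Z,Y,R,h)$ extends all the constructed systems. By (a) and (b), each $R(y_i)$ contains every $d_\gamma$. If some $R(y_i)$ is included in every $C_\alpha$, we are done.

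Otherwise there are $\alpha<\tau$ and $I\subseteq\tau^+$ of size $\tau^+$ such that $R(y_i)\not\subseteq C_\alpha$ for all $i\in I$. Choose $j\in I$ with $|I\cap j|=\tau$, and then $i\in I\cap j$ with $g(i,j)\ge\alpha$. The smaller of $R(y_i)$ and $R(y_j)$ is included in $h\{y_i,y_j\}=C_{g(i,j)}\subseteq C_\alpha$. This contradiction proves the claim.

Now let $\{A_\beta:\beta<\nu\}$ be a counterexample to the lemma. By minimality, choose $e_\gamma\in\bigcap_{\beta\le\gamma}A_\beta$ for each $\gamma<\nu$. Some $B\in M$ contains every $e_\gamma$. To see this, build an increasing chain of elements of $M$, adding $e_\gamma$ at step $\gamma$ and using Lemma 3.4 at limits and at the end.

We construct a decreasing sequence of elements $B_\beta\in M$, for $\beta<\nu$, with
$$\{e_\gamma:\beta\le\gamma<\nu\}\subseteq B_\beta\subseteq A_\beta.$$
Put $B_0=B\cap A_0$ and $B_{\beta+1}=B_\beta\cap A_{\beta+1}$. At a limit $\beta$, apply the claim to a cofinal subsequence of $\langle B_\alpha:\alpha<\beta\rangle$ of length $\operatorname{cf}\beta$ and to the points $e_\gamma$ with $\gamma\ge\beta$. Then intersect the resulting set with $A_\beta$.

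By Lemma 3.4 the sets $B_\beta$ have a common member. It lies in every $A_\beta$, a contradiction. ∎

*Proof of Proposition 3.1.* By Lemma 3.5, some $[f]\in M$ belongs to $A^\kappa/\mathcal U$ for every $A\in\mathcal A$. By (Q3), there is $X\in\mathbb Q$ with $f^{-1}[A]\in L(X)$ for all $A\in\mathcal A$. Both $f$ and $X$ lie in $V$. The ultrafilters $U_\xi=\{A\subseteq H(\kappa):f^{-1}[A]\in X_\xi\}$ are as required. ∎

## 4. Proof of Theorem B

We first return from ultrafilters to ordinary pseudo-intersections.

**Lemma 4.1.** Suppose that $\kappa\le\lambda<\mathfrak p(\kappa)$ and $\lambda^{<\kappa}<\mathfrak t(\kappa)$. Let $\mathcal H$ and $\mathcal S$ be families of subsets of a set of size $\kappa$, with $|\mathcal H|\le\lambda$ and $0<|\mathcal S|<\mathfrak t(\kappa)$. Suppose that $\mathcal H\cup\{S\}$ has the SIP for every $S\in\mathcal S$. Then $\mathcal H$ has a pseudo-intersection $Z$ with $|Z\cap S|=\kappa$ for all $S\in\mathcal S$.

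*Proof.* We may assume that the underlying set is $\kappa$ and that $\mathcal H$ contains all final segments of $\kappa$. Let $\mathcal H'$ be the family of intersections of fewer than $\kappa$ members of $\mathcal H$. The sets
$$[B]^{<\omega}\quad(B\in\mathcal H'),\qquad \widehat S=\{w\in[\kappa]^{<\omega}:w\cap S\ne\emptyset\}\quad(S\in\mathcal S)$$
have the finite intersection property, and there are fewer than $\mathfrak t(\kappa)$ of them. Let $\langle U_\xi:\xi<\kappa\rangle$ be given by Proposition 3.1. Put
$$\Omega=\{(\xi,v):\xi<\kappa,\ v\in[\kappa]^{<\kappa},\ [v]^{<\omega}\in U_\xi\}.$$

Each $U_\xi$ contains a set of size less than $\kappa$. So for every $B\in\mathcal H'$ and almost all $\xi$, there is $v\subseteq B$ with $(\xi,v)\in\Omega$. It follows that the sets
$$\{(\xi,v)\in\Omega:\xi\ge\xi_0,\ v\subseteq B\}\qquad(\xi_0<\kappa,\ B\in\mathcal H)$$
have the SIP. There are at most $\lambda$ of them, so they have a pseudo-intersection $Z'\subseteq\Omega$.

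Put $Z=\bigcup\{v:(\xi,v)\in Z'\}$. By the regularity of $\kappa$, $Z\subseteq^*B$ for all $B\in\mathcal H$. Given $S\in\mathcal S$ and $\eta<\kappa$, almost every $(\xi,v)\in Z'$ satisfies both $v\subseteq\kappa\setminus\eta$ and $\widehat S\in U_\xi$. For such a pair, $[v]^{<\omega}$ meets $\widehat S$, so $v$ meets $S\setminus\eta$. Thus $Z\cap S$ is unbounded. ∎

Now suppose, towards a contradiction, that
$$\theta=\mathfrak p(\kappa)=\lambda^+\quad\text{and}\quad\theta^{<\kappa}<\mathfrak t(\kappa).$$
Let $\{A_\beta:\beta<\theta\}\subseteq\mathcal P(\kappa)$ have the SIP. We shall find a pseudo-intersection, contradicting $\theta=\mathfrak p(\kappa)$.

The plan is to code each initial segment of the family by a single function, using a variant of Jensen–Solovay almost disjoint coding. One application of Lemma 4.1 then produces a whole decreasing sequence of length $\theta$ at once.

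### Step 1: coding

Fix distinct functions $x_i\in{}^\kappa2$ for $i<\lambda$, and surjections $f_\beta:\lambda\to\beta$ for $0<\beta<\theta$. By recursion on $\beta<\theta$ we define functions $z_\beta:\kappa\to H(\kappa)$ of the form
$$z_\beta(\zeta)=(A_\beta\cap\zeta,\ \ell_\beta(\zeta),\ \varphi_{\beta,\zeta}).$$
For $\beta=0$, put $\ell_0(\zeta)=0$ and $\varphi_{0,\zeta}=\emptyset$. For $\beta>0$, we require that $\zeta<\ell_\beta(\zeta)<\kappa$, that $\varphi_{\beta,\zeta}$ is a function, and that for every $i<\lambda$ there is $\rho(\beta,i)<\kappa$ with
$$\varphi_{\beta,\zeta}\big(x_i{\restriction}\ell_\beta(\zeta)\big)=z_{f_\beta(i)}{\restriction}\zeta\qquad\text{for all }\zeta\ge\rho(\beta,i).\tag{2}$$

To achieve this, consider the $\kappa$ pairs $(\ell,\varphi)$ in which $\ell<\kappa$ and $\varphi$ is a partial function of size less than $\kappa$ from ${}^\ell2$ to ${}^\ell H(\kappa)$. The sets
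$$\{(\ell,\varphi):\ell>\xi,\ \varphi(x_i{\restriction}\ell)=z_{f_\beta(i)}{\restriction}\ell\}\qquad(\xi<\kappa,\ i<\lambda)$$
have the SIP, because any fewer than $\kappa$ of the $x_i$ have distinct restrictions to every sufficiently large $\ell$. Since $\lambda<\mathfrak p(\kappa)$, they have a pseudo-intersection. Choose from it distinct pairs $(\ell_\beta(\zeta),\varphi_\zeta)$, for $\zeta<\kappa$, with $\ell_\beta(\zeta)>\zeta$. Obtain $\varphi_{\beta,\zeta}$ by restricting each value of $\varphi_\zeta$ to $\zeta$.

### Step 2: positive sets

Let $\Omega^*$ be the set of triples $y=(\xi,\eta,b)$ with $\xi<\eta<\kappa$, $b\subseteq{}^\eta2$ and $|b|<\kappa$. It has size $\kappa$.

For such a $y$, write $\beta\to_y\alpha$ if $\beta>0$ and there is $i<\lambda$ with
$$\alpha=f_\beta(i),\qquad x_i{\restriction}\eta\in b,\qquad\rho(\beta,i)<\eta.$$
Say that $\alpha$ is *$y$-reachable* from $\beta$ if there is a finite $\to_y$-path from $\beta$ to $\alpha$, possibly of length zero. Put
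$$T_\beta(y)=[\xi,\eta)\cap\bigcap\{A_\alpha:\alpha\text{ is }y\text{-reachable from }\beta\}.$$
Then $T_\beta(y)\subseteq A_\beta$, and $\beta\to_y\alpha$ implies $T_\beta(y)\subseteq T_\alpha(y)$.

Let $\mathcal H$ consist of the sets
$$\{(\xi,\eta,b)\in\Omega^*:\xi\ge\xi_0,\ x_i{\restriction}\eta\in b\}\qquad(\xi_0<\kappa,\ i<\lambda),$$
and let $S_\beta=\{y\in\Omega^*:T_\beta(y)\ne\emptyset\}$.

**Lemma 4.2.** For each $\beta<\theta$, the family $\mathcal H\cup\{S_\beta\}$ has the SIP.

*Proof.* Fix $a\in[\lambda]^{<\kappa}$ and $\xi<\kappa$. It suffices to find $\eta$ such that
$$y=(\xi,\eta,\{x_i{\restriction}\eta:i\in a\})\in S_\beta.$$

Let $\Gamma$ be the closure of $\{\beta\}$ under the maps $\alpha\mapsto f_\alpha(i)$, for $\alpha>0$ and $i\in a$. Then $|\Gamma|<\kappa$, so there is $e\ge\xi$ in $\bigcap_{\alpha\in\Gamma}A_\alpha$. Choose a limit ordinal $\eta\in(e,\kappa)$ such that $\rho(\alpha,i)<\eta$ and $\ell_\alpha(\zeta)<\eta$ for all $\alpha\in\Gamma\setminus\{0\}$, $i\in a$ and $\zeta<\eta$.

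We show that for every $\alpha'$ that is $y$-reachable from $\beta$, there is $\alpha\in\Gamma$ with $z_{\alpha'}{\restriction}\eta=z_\alpha{\restriction}\eta$. The proof is by induction on the length of the path. The case $\alpha'=\beta$ is trivial.

Suppose that $\alpha'$ and $\alpha$ are so related, and that $i'$ witnesses $\alpha'\to_yf_{\alpha'}(i')$. Since $\ell_\alpha(0)=\ell_{\alpha'}(0)>0$, we have $\alpha>0$. Choose $i\in a$ with $x_i{\restriction}\eta=x_{i'}{\restriction}\eta$. Both $\rho(\alpha,i)$ and $\rho(\alpha',i')$ are below $\eta$. So for all sufficiently large $\zeta<\eta$, equation (2) gives
$$z_{f_{\alpha'}(i')}{\restriction}\zeta=\varphi_{\alpha',\zeta}\big(x_{i'}{\restriction}\ell_{\alpha'}(\zeta)\big)=\varphi_{\alpha,\zeta}\big(x_i{\restriction}\ell_\alpha(\zeta)\big)=z_{f_\alpha(i)}{\restriction}\zeta.$$
Since $\eta$ is a limit and $f_\alpha(i)\in\Gamma$, this completes the induction.

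The value $z_\alpha(e+1)$ determines whether $e\in A_\alpha$. Hence $e\in A_{\alpha'}$ for every $\alpha'$ that is $y$-reachable from $\beta$. So $e\in T_\beta(y)$. ∎

### Step 3: the tower

By Lemmas 4.1 and 4.2, $\mathcal H$ has a pseudo-intersection $Z\subseteq\Omega^*$ that meets every $S_\beta$ in $\kappa$ points. Put
$$T^*_\beta=\{(y,e):y\in Z,\ e\in T_\beta(y)\}\qquad(\beta<\theta).$$
Each $T^*_\beta$ has size $\kappa$.

Let $\alpha<\beta$, say $\alpha=f_\beta(i)$. Almost every $y=(\xi,\eta,b)\in Z$ satisfies $x_i{\restriction}\eta\in b$ and $\rho(\beta,i)\le\xi<\eta$. For such $y$ we have $\beta\to_y\alpha$, and so $T_\beta(y)\subseteq T_\alpha(y)$. Each $T_\beta(y)$ has size less than $\kappa$. Therefore $T^*_\beta\subseteq^*T^*_\alpha$.

Since $\theta$ is regular and $\kappa<\theta<\mathfrak t(\kappa)$, (T) gives a pseudo-intersection $T\subseteq T^*_0$ of this sequence. Let
$$A=\{e:(y,e)\in T\text{ for some }y\}.$$
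For every $\xi_0<\kappa$, almost all $y\in Z$ have first coordinate at least $\xi_0$. So fewer than $\kappa$ pairs $(y,e)\in T^*_0$ have $e<\xi_0$, and hence $|A|=\kappa$.

For every $\beta<\theta$, the set $A\setminus A_\beta$ is contained in the projection of $T\setminus T^*_\beta$, which has size less than $\kappa$. Thus $A$ is a pseudo-intersection of $\{A_\beta:\beta<\theta\}$. The family was arbitrary, so this contradicts $\theta=\mathfrak p(\kappa)$ and proves Theorem B. ∎

## 5. Remaining cases

Theorems A and B do not decide whether $\mathfrak p(\kappa)<\mathfrak t(\kappa)$ is consistent with $\operatorname{cf}(\mathfrak p(\kappa))>\kappa$. By Theorem B, in such a model either SCH fails, or $\mathfrak p(\kappa)$ is weakly inaccessible or singular.
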